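\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\e}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\hp}{\hat{\mathcal{P}}}
\newcommand{\hg}{\hat{\Gamma}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\one}{\mathbf{1}}

\newtheorem{theorem}{\bf Theorem}
\newtheorem{lemma}{\bf Lemma}
\newtheorem{proposition}{\bf Proposition}

\begin{document}

\title{The Legendre structure of the Parisi formula\\ in an external field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Parisi formula remains concave in the squared inverse
temperature in any external field, as predicted by Auffinger and Chen, and we find
its Legendre representation. The concavity extends to all multi-species Ising
models, convex or not. For these, we also show that the free energy is the smallest
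critical value of the Parisi functional. If the field $h$ is not multiplied by the
inverse temperature, the Parisi PDE solution is concave in the order parameter path
exactly when $\tanh^2h\leq 1/3$.
\end{abstract}

\section{Introduction and main results}

The mixed $p$-spin model is the centered Gaussian process $H_N$ on $\{-1,+1\}^N$
with covariance
$$
\e H_N(\sigma^1)H_N(\sigma^2)=N\xi(R_{1,2}),\qquad
R_{1,2}=\frac1N\sum_{i=1}^N\sigma_i^1\sigma_i^2,
$$
where $\xi(t)=\sum_{n\geq2}c_nt^n$ is not identically zero, $c_n\geq0$ and
$\sum_n2^nc_n<\infty$. Write $\mathcal M$ for the set of distribution functions on
$[0,1]$ with the $L^1$ distance. Given $\alpha\in\mathcal M$ and $\beta>0$, let
$\Phi_{\alpha,\beta}$ solve the Parisi PDE
$$
\partial_t\Phi_{\alpha,\beta}=-\frac{\beta^2\xi''(t)}2
\bigl(\partial_{xx}\Phi_{\alpha,\beta}+\alpha(t)(\partial_x\Phi_{\alpha,\beta})^2\bigr),
\qquad\Phi_{\alpha,\beta}(1,x)=\log\cosh x.
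$$
For an external field $h\in\R$ and $\gamma=\beta^2$, put
$$
\hp(\alpha,\gamma)=\log2+\Phi_{\alpha,\sqrt\gamma}(0,\sqrt\gamma h)
-\frac\gamma2\int_0^1\alpha(t)t\xi''(t)dt.
$$
By the theorems of Guerra \cite{G03}, Talagrand \cite{T06} and Panchenko \cite{P14},
$$
\lim_{N\to\infty}\frac1N\e\log\sum_\sigma
\exp\beta\Bigl(H_N(\sigma)+h\sum_{i=1}^N\sigma_i\Bigr)
=\hp(\gamma):=\min_{\alpha\in\mathcal M}\hp(\alpha,\gamma).
$$
The functional is continuous and strictly convex in $\alpha$ \cite{AC15b}. Its
minimizer, the Parisi measure, will be denoted by $\alpha_\gamma$.

For $h=0$, Auffinger and Chen \cite{AC16} settled two conjectures of Guerra. They
proved that $\hp(\alpha,\gamma)$ is concave in $\gamma$, and they wrote
$\hp(\gamma)$ as a Legendre transform in which $\gamma$ is conjugate to $\alpha$. On
numerical grounds, they predicted that both results hold with the field
$\sqrt\gamma h$, and that both fail when this field is replaced by a fixed $h$.

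Their theorem has recently been strengthened. At zero field, Chen, Issa and Mourrat
\cite{CIM} and Ho \cite{Ho} proved concavity in the whole order parameter path, and
\cite{CIM} used it to compute the free energy of non-convex multi-species models.
This property fails in a strong field \cite[Section 6]{M21}. Boursier and Mourrat
\cite{BM} recovered it by fixing the magnetization, and so obtained the free energy
in a field. That free energy is a maximum over magnetizations, and a maximum of
concave functions need not be concave. The purpose of this paper is to find the
concavity that survives in a field when the magnetization is free. We begin with
the predictions of \cite{AC16}. Set
$$
h_*=\operatorname{artanh}(1/\sqrt3)=\tfrac12\log(2+\sqrt3).
$$

\begin{theorem}\label{thm1}
For all $\alpha\in\mathcal M$ and $h\neq0$, the functions
$\Phi_{\alpha,\sqrt\gamma}(0,\sqrt\gamma h)$ and $\hp(\gamma)$ are strictly concave
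in $\gamma>0$. If $|h|\leq h_*$, then $\Phi_{\alpha,\sqrt\gamma}(0,h)$ is also
concave in $\gamma$.
\end{theorem}

The prediction about the Legendre structure needs a correction, because the field
brings in a second conjugate variable. For
$(\alpha,\chi)\in\mathcal M\times[0,1]$, define
$$
\mathcal E(\alpha,\chi)=\frac12\int_0^1\alpha(t)\xi'(t)dt+\frac{h^2\chi}2,\qquad
\hg(\alpha,\chi)=\sup_{\gamma>0}\bigl(\hp(\alpha,\gamma)-\gamma\mathcal E(\alpha,\chi)\bigr).
$$
The function $\hg$ is convex, being a supremum of convex functions. For $h\ne0$, let
$\chi_\gamma=\partial_x\Phi_{\alpha_\gamma,\sqrt\gamma}(0,\sqrt\gamma h)/(\sqrt\gamma h)$
be the ratio of the magnetization to the field.

\begin{theorem}[Legendre structure]\label{thm2}
Let $h\neq0$ and $\gamma>0$. Then
\begin{equation}\label{leg1}
\hp(\gamma)=\min_{(\alpha,\chi)\in\mathcal M\times[0,1]}
\bigl(\hg(\alpha,\chi)+\gamma\mathcal E(\alpha,\chi)\bigr),
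\end{equation}
and $(\alpha_\gamma,\chi_\gamma)$ is the only minimizer. In the other direction,
\begin{equation}\label{leg2}
\hg(\alpha_\gamma,\chi_\gamma)=\max_{\gamma'>0}
\bigl(\hp(\gamma')-\gamma'\mathcal E(\alpha_\gamma,\chi_\gamma)\bigr),
\end{equation}
and $\gamma$ is the only maximizer. The variable $\chi$ cannot be dropped:
$\inf_\alpha(\hg(\alpha,0)+\gamma\mathcal E(\alpha,0))>\hp(\gamma)$.
\end{theorem}

Theorem \ref{thm1} is a special case of a joint concavity in the temperature and
the order parameter. Let $\Q$ be the set of bounded nondecreasing paths
$q:[0,1)\to[0,\infty)$, identified when they agree almost everywhere. Integrals of
paths are over $[0,1)$. For $q\in\Q$ and $T\geq\sup q$, let $a(t)$ be the Lebesgue
measure of $\{q\leq t\}$, and let $U$ solve
\begin{equation}\label{pde}
\partial_tU+\tfrac12\bigl(\partial_{xx}U+a(t)(\partial_xU)^2\bigr)=0,\qquad
U(T,x)=\log\cosh x-T/2.
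\end{equation}
The quantity $\Psi(q,h):=U(0,h)$ does not depend on $T$. If $\alpha^{-1}$ is the
quantile function of $\alpha$, a change of time gives
\begin{equation}\label{time}
\Phi_{\alpha,\sqrt\gamma}(0,x)=\Psi(\gamma\,\xi'\circ\alpha^{-1},x)+\gamma\xi'(1)/2.
\end{equation}

\begin{theorem}[Joint concavity]\label{thm3}
Let $h\in\R$.
\begin{itemize}
\item[$(i)$] Let $q,\tilde q\in\Q$ and $\gamma_0,\gamma_1>0$. Put
$\gamma_\tau=(1-\tau)\gamma_0+\tau\gamma_1$ and
$\theta_\tau=\tau\gamma_1/\gamma_\tau$. Then, with $0^0=1$,
$$
\varphi(\tau):=\Psi\bigl(\gamma_\tau\,q^{1-\theta_\tau}\tilde q^{\,\theta_\tau},
\sqrt{\gamma_\tau}\,h\bigr)
$$
is concave on $[0,1]$. If $h\neq0$ and $\gamma_0\neq\gamma_1$, then
$\varphi(\tau)+\kappa\tau^2$ is concave for some $\kappa>0$ that depends only on
$h,\gamma_0,\gamma_1$ and an upper bound for $q$ and $\tilde q$.
\item[$(ii)$] The function $\Psi(\cdot,h)$ is concave on $\Q$ if and only if
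$|h|\leq h_*$.
\end{itemize}
\end{theorem}

With $\gamma_0=\gamma_1$, part $(i)$ says that $\Psi(q,h)$ is concave in $\log q$
for every $h$. In part $(ii)$, the case $h=0$ is the theorem of \cite{CIM,Ho}, and
the failure for $|h|>h_*$ was known; see \cite[Section 6]{M21} and the introduction
of \cite{CIM}. We prove concavity in the entire remaining range.

Joint concavity lets us treat models for which the Parisi formula is false. Let $S$
be a finite set of species, and partition $\{1,\ldots,N\}$ into sets $I_{N,s}$ with
$|I_{N,s}|/N\to\lambda_s>0$. The overlap is now the vector with coordinates
$(\lambda_sN)^{-1}\sum_{i\in I_{N,s}}\sigma_i^1\sigma_i^2$, and $H_N$ has covariance
$N\xi(R_{1,2})$, where
$$
\xi(x)=\sum_{n\in\mathbb Z_+^S\setminus\{0\}}c_nx^n,\qquad c_n\geq0,\qquad
x^n=\prod_{s}x_s^{n_s}.
$$
The series is assumed to converge on all of $\R^S$. No convexity is assumed, so the
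bipartite model $\xi(x)=x_1x_2$ is included. For $h\in\R^S$, the limit
$$
F(\xi,h)=\lim_{N\to\infty}\frac1N\e\log\sum_\sigma e^{H_N(\sigma)+h\cdot\sigma},
\qquad h\cdot\sigma:=\sum_sh_s\sum_{i\in I_{N,s}}\sigma_i,
$$
exists by \cite{BM}. Let $\D$ be the set of $(p,q)\in\Q^S\times\Q^S$ such that
$p_s\leq1$ for all $s$, and write $pq=(p_sq_s)_{s\in S}$. The Parisi functional in
this setting is
$$
\J_{\xi,h}(p,q)=\log2+\sum_s\lambda_s\Bigl(\Psi(q_s,h_s)+\frac12\int p_sq_s\Bigr)
+\frac12\Bigl(\xi(\one)-\int\xi(p)\Bigr).
$$
A pair $(p,q)\in\D$ is a \emph{critical point} if
\begin{equation}\label{crit}
p_s=-2\partial_q\Psi(q_s,h_s),\qquad\lambda_sq_s=\partial_s\xi(p),\qquad s\in S.
\end{equation}
The derivative $\partial_q\Psi$ is computed in Proposition \ref{first}.

\begin{theorem}[Multi-species models]\label{thm4}
Let $h\in\R^S$.
\begin{itemize}
\item[$(i)$] For every $\xi$, the function
$\gamma\mapsto F(\gamma\xi,\sqrt\gamma h)$ is concave on $(0,\infty)$, and strictly
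so if $h\neq0$.
\item[$(ii)$] For every $\xi$, $F(\xi,h)$ is the smallest critical value of
$\J_{\xi,h}$, and
\begin{equation}\label{minmax}
F(\xi,h)=\min_{\rho\in\Q^S}\ \sup_{(p,q)\in\D:\ pq=\rho}\J_{\xi,h}(p,q).
\end{equation}
\item[$(iii)$] The function $\xi\mapsto F(\xi,h)$ is concave if and only if
$\max_s|h_s|\leq h_*$. The same condition is necessary and sufficient for the Hopf
formula
\begin{equation}\label{hopf}
F(\xi,h)=\min_{p\in\Q^S,\ p\leq\one}\ \sup_{q\in\Q^S}\J_{\xi,h}(p,q)
\end{equation}
to hold for every $\xi$.
\end{itemize}
\end{theorem}

Some comments are in order. For $h=0$, formula \eqref{hopf} is due to \cite{CIM}.
For general $h$, it was known from \cite{CM,Ch,BM} that $F(\xi,h)$ is some critical
value, and part $(ii)$ says which one. Our proof of Theorem \ref{thm4} uses that
fact and the martingale formula of the preprint \cite{BM}; both are stated in
Section \ref{sec5}. Theorems \ref{thm1}--\ref{thm3} use neither.

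We record two consequences for an arbitrary multi-species model. The first excludes
first order transitions in the temperature and bounds the specific heat. The second
identifies moments of the overlap.

\begin{proposition}\label{prop1}
The function $G(\beta)=F(\beta^2\xi,\beta h)$ has a locally Lipschitz derivative on
$(0,\infty)$, and $0\leq G''\leq G'/\beta$ almost everywhere. If
$\langle\cdot\rangle_\beta$ is the Gibbs average for
$e^{\beta(H_N+h\cdot\sigma)}$, then
$$
\lim_{N\to\infty}\e\Bigl\langle\xi(R_{1,2})-\frac{h\cdot\sigma^1}{\beta N}\Bigr\rangle_\beta
$$
exists and is nondecreasing in $\beta$. It is strictly increasing if $h\neq0$.
\end{proposition}

\begin{proposition}\label{prop2}
Let $(p,q)$ be a critical point of $\J_{\xi,h}$ with the smallest value. If $c_n>0$,
then $\lim_{N\to\infty}\e\langle R_{1,2}^n\rangle_1=\int p^n$.
\end{proposition}

Section \ref{sec2} examines constant paths, where the obstructions to concavity can
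be seen directly. Section \ref{sec3} computes the first derivatives of $\Psi$.
Section \ref{sec4} proves the inequalities that control its second derivatives, and
Section \ref{sec5} deduces the results above.

\section{The replica symmetric case}\label{sec2}

Throughout the paper, $z$ is a standard Gaussian variable. For the constant path
$q\equiv t$,
$$
\Psi(t,h)=\e\log\cosh(h+\sqrt tz)-t/2.
$$
Since $\tanh x/x$ decreases on $(0,\infty)$, the function
$\gamma\mapsto\log\cosh(\sqrt\gamma x)$ is concave for every $x$. Hence
$\Psi(\gamma t,\sqrt\gamma h)$ is concave in $\gamma$.

Two natural strengthenings of this fact are false. First, the heat equation gives
\begin{equation}\label{rs}
\partial_t^2\Psi(0,h)=\tfrac14(\log\cosh)''''(h)
=\tfrac12(1-\tanh^2h)(3\tanh^2h-1).
\end{equation}
This is positive when $|h|>h_*$, which is the obstruction noted in \cite{M21,CIM}.
Second, one might try to treat $h^2$ as one more variance. This works for spherical
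spins, where the field acts as a translation of the path \cite{CIM2}. For Ising
spins,
$$
\Psi(t,\sqrt y)=\frac y2-\frac{y^2+6yt+3t^2}{12}+O\bigl((y+t)^3\bigr),
$$
and the quadratic form is indefinite. So $\Psi$ is not jointly concave in $(q,h^2)$,
even in weak fields. Theorem \ref{thm3}$(i)$ avoids both obstructions by
interpolating the paths geometrically.

\section{Derivatives of the Parisi PDE solution in the path and the field}\label{sec3}

Write $u=\partial_xU$ and
$$
\LL=\partial_t+\tfrac12\partial_{xx}+au\,\partial_x.
$$
Let $W$ be a standard Brownian motion, and let $X$ solve
$dX_t=a(t)u(t,X_t)dt+dW_t$ with $X_0=h$. Define
$$
p_{q,h}(r)=\e\,u\bigl(q(r),X_{q(r)}\bigr)^2,\qquad\mu_{q,h}=u(0,h).
$$

Most of our computations concern step paths
\begin{equation}\label{step}
q=\sum_{l=1}^kq_l1_{[m_{l-1},m_l)},\qquad 0=m_0<\cdots<m_k=1,\qquad
0=q_0<q_1<\cdots<q_k<q_{k+1}=T.
\end{equation}
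In this case $a=m_l$ on $[q_l,q_{l+1})$. For $1\leq j\leq k$, let $v_j$ be the
bounded solution of
$$
\LL v_j=0\ \text{ on }[0,q_j]\times\R,\qquad v_j(q_j,\cdot)=u(q_j,\cdot)^2.
$$
Put $p_j(x)=v_j(0,x)$ and $\delta_j=m_j-m_{j-1}$, so that $p_{q,h}=p_j(h)$ on
$[m_{j-1},m_j)$. For $t\in[q_l,q_{l+1}]$ and $x'=x+\sqrt{q_{l+1}-t}\,z$, the
Hopf--Cole transformation gives
$$
U(t,x)=\frac1{m_l}\log\e e^{m_lU(q_{l+1},x')},\qquad
v_j(t,x)=\e\,v_j(q_{l+1},x')e^{m_l(U(q_{l+1},x')-U(t,x))}\quad(l<j),
$$
where the first expression is a plain expectation if $l=0$. We use the following
standard consequences; see \cite{AC15a} and \cite[Chapter 14]{T11}. The functions
$U$ and $v_j$ are even in $x$. The functions $u$, $v_j$ and all their
$x$-derivatives are bounded, jointly continuous, and smooth between the times $q_l$.
Moreover $|u|\leq1$ and $0<u_x\leq1$. Finally, for fixed $(m_l)$, both $\Psi(q,h)$
and $p_j(h)$ are smooth in $(q_1,\ldots,q_k,h)$.

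The next proposition is known in several forms \cite{T11,CM,CIM}. We prove the
version that we need.

\begin{proposition}\label{first}
For $q,\tilde q\in\Q$,
\begin{equation}\label{lip}
|\Psi(\tilde q,h)-\Psi(q,h)|\leq\tfrac12\|\tilde q-q\|_1.
\end{equation}
If $(q,h)$ is fixed and $\varepsilon=\|\tilde q-q\|_\infty+|\tilde h-h|\to0$, then
$\mu_{\tilde q,\tilde h}\to\mu_{q,h}$ and
\begin{equation}\label{var}
\Psi(\tilde q,\tilde h)=\Psi(q,h)-\frac12\int p_{q,h}(\tilde q-q)
+\mu_{q,h}(\tilde h-h)+o(\varepsilon).
\end{equation}
Thus $-2\partial_q\Psi(q,h)=p_{q,h}$. Also, as $\varepsilon\downarrow0$,
\begin{equation}\label{shift}
p_{q+\varepsilon,h}=\e\,p_{q,h+\sqrt\varepsilon z}=p_{q,h}+O(\sqrt\varepsilon)
\quad\text{uniformly on }[0,1).
\end{equation}
\end{proposition}

\begin{proof}
Take step paths first, with a common $T$, and mark with a tilde the objects attached
to $\tilde q$. The difference $D=\tilde U-U$ vanishes at time $T$ and satisfies
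$$
D_t+\tfrac12D_{xx}+\tfrac12a(u+\tilde u)D_x=-\tfrac12(\tilde a-a)\tilde u^2.
$$
Let $dY_t=\frac12a(t)(u+\tilde u)(t,Y_t)dt+dW_t$ with $Y_0=h$. It\^o's formula and
Fubini's theorem give
\begin{equation}\label{exact}
D(0,h)=\frac12\int_0^T(\tilde a-a)(t)\,\e\tilde u(t,Y_t)^2dt
=-\frac12\int_0^1\int_{q(r)}^{\tilde q(r)}\e\tilde u(t,Y_t)^2dt\,dr.
\end{equation}
Starting $Y$ at other points of space-time shows that
$\|D\|_\infty\leq\frac12\|\tilde q-q\|_1$. Since $|D_{xx}|\leq1$, we also have
$\|\tilde u-u\|_\infty\leq2\|D\|_\infty^{1/2}$. Hence $U$ and $u$, and by Gronwall's
lemma $X$ and $Y$, depend continuously on the paths. So these bounds and
\eqref{exact} extend to $\Q$, which proves \eqref{lip} and the continuity of $\mu$.

As $\tilde q\to q$, the function $\e\tilde u(t,Y_t)^2$ converges uniformly to the
continuous function $\e u(t,X_t)^2$. Together with \eqref{exact} and
$\Psi(\tilde q,\tilde h)-\Psi(\tilde q,h)=\mu_{\tilde q,h}(\tilde h-h)+O(\varepsilon^2)$,
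this gives \eqref{var}.

Replacing $q$ by $q+\varepsilon$ inserts an initial time interval of length
$\varepsilon$ on which $a=0$. This is the first equality in \eqref{shift}. The second
holds because $X_t$ is an $e^T$-Lipschitz function of its starting point.
\end{proof}

For step paths, \eqref{var} reads
\begin{equation}\label{grad}
\partial_{q_l}\Psi(q,h)=-\tfrac12\delta_l\,p_l(h),\qquad\partial_h\Psi(q,h)=u(0,h).
\end{equation}

\section{Auxiliary inequalities}\label{sec4}

In this section $q$ has the form \eqref{step}, and $\vartheta=\tanh x$. Our tool is
the following form of the maximum principle.

\begin{lemma}\label{mp}
Let $w$ be continuous on $[0,T']\times[0,\infty)$ with $|w|\leq Ce^{Cx}$. Suppose
that, for $x>0$ and outside finitely many times, $w$ is $C^{1,2}$ and
$$
w_t+\tfrac12w_{xx}+bw_x+cw\leq0,\qquad b\leq C(1+1/x),\qquad c\leq C.
$$
If $w(T',\cdot)\geq0$ and $w(\cdot,0)\geq0$, then $w\geq0$.
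\end{lemma}

\begin{proof}
By backward induction and continuity, we may assume that there are no exceptional
times. Replacing $w$ by $e^{Ct}w$, we may assume $c\leq0$. Let
$f=e^{K(T'-t)}\cosh((C+1)x)$. Since $b\tanh((C+1)x)$ is bounded above,
$f_t+\frac12f_{xx}+bf_x+cf<0$ for large $K$. Fix $\varepsilon>0$. If
$w+\varepsilon f$ took a negative value, it would attain a negative minimum at a
point with $t<T'$ and $x>0$. At that point, the operator applied to
$w+\varepsilon f$ would be nonnegative, a contradiction. Now let
$\varepsilon\downarrow0$.
\end{proof}

The condition at $x=0$ is automatic when $w$ is odd in $x$. We first describe the
shape of $u$. The sign of $u_{xx}$ is a classical inequality of GHS type (compare
\cite{EMN}), and estimates on the spatial derivatives of the Parisi PDE solution are
also central in \cite{L}. We claim no novelty for the next lemma.

\begin{lemma}\label{shape}
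For $0\leq t\leq T$ and $x>0$,
\begin{gather}
0<u\leq\vartheta,\qquad u_{xx}\leq0,\qquad
u-xu_x\geq e^{-6T}\bigl(\vartheta-x(1-\vartheta^2)\bigr)>0,\label{sh1}\\
u_{xx}+2uu_x\geq0,\qquad\frac{u_x}u\geq\frac{1-\vartheta^2}\vartheta.\label{sh2}
\end{gather}
\end{lemma}

\begin{proof}
Differentiating \eqref{pde}, we get
$$
\LL u=0,\qquad\LL u_x=-au_x^2,\qquad(\LL+3au_x)u_{xx}=0,
$$
and $u(T,x)=\vartheta$. Since $u$ is odd and $u_x>0$, we have $u>0$. The function
$w=\vartheta-u$ satisfies
$\LL w+a(1-\vartheta^2)w=-(1-a)\vartheta(1-\vartheta^2)\leq0$, so $u\leq\vartheta$ by
Lemma \ref{mp}.

Let $\phi=-\vartheta''=2\vartheta(1-\vartheta^2)$. Then
$\phi''=(12\vartheta^2-8)\phi\geq-8\phi$. Also
$\phi'=2(1-3\vartheta^2)(1-\vartheta^2)$ and $0\leq au\leq\vartheta$, so
$au\phi'\geq-2\phi$. Thus $(\LL+3au_x)(e^{-6(T-t)}\phi)\geq0$, and Lemma \ref{mp}
gives $-u_{xx}\geq e^{-6(T-t)}\phi$. Since
$u-xu_x=-\int_0^xyu_{xx}(t,y)dy$, this proves \eqref{sh1}.

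Next, $\LL(u_x+u^2)=(1-a)u_x^2$. Therefore $w=u_{xx}+2uu_x$ satisfies
$$
(\LL+au_x)w=2(1-a)u_xu_{xx}\leq0,\qquad w(T,\cdot)=0,
$$
and $w\geq0$. As $u\leq\vartheta$, it follows that $u_x\cosh^2x$ is nondecreasing on
$[0,\infty)$. Hence $u(t,x)\leq u_x(t,x)\cosh^2x\int_0^x\cosh^{-2}y\,dy$, which is
the last claim.
\end{proof}

The following lemma contains the two main estimates. The first leads to
Theorem \ref{thm3}$(i)$, and the second produces the threshold $h_*$.

\begin{lemma}\label{key}
For $1\leq l\leq k$ and $x>0$,
\begin{equation}\label{key1}
0\leq xp_l'(x)\leq2p_l(x)
\end{equation}
and
\begin{equation}\label{key2}
p_l''(x)\geq\frac{1-3\tanh^2x}{\tanh x}\,p_l'(x).
\end{equation}
Moreover, $\partial_xv_l\geq0$ on $[0,q_l]\times[0,\infty)$.
\end{lemma}

\begin{proof}
Write $v=v_l$ and $y=v_x$, and work on $[0,q_l]\times[0,\infty)$. We have
$(\LL+au_x)y=0$, and $y=2uu_x\geq0$ at time $q_l$. So $y\geq0$.

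Let $Z=2v-xy$. Then $\LL Z=-a(u-xu_x)y-y_x$ and $Z_x=y-xy_x$. By \eqref{sh1},
$$
\LL Z-\frac{Z_x}x=-a(u-xu_x)y-\frac yx\leq0.
$$
At $x=0$ we have $Z=2v\geq0$, and at time $q_l$ we have $Z=2u(u-xu_x)\geq0$.
Lemma \ref{mp} gives $Z\geq0$, which proves \eqref{key1}.

For \eqref{key2}, we compare $y$ with $f=ue^{-2U}$. From $\LL U=au^2/2$ we get
$\LL e^{-2U}=(2-a)u^2e^{-2U}$, and therefore
$$
(\LL+au_x)f=Vf,\qquad V:=(2-a)(u^2-u_x).
$$
By \eqref{sh1}, $V_x=(2-a)(2uu_x-u_{xx})\geq0$. The ratio $\eta=y/f\geq0$ solves
$$
\eta_t+\tfrac12\eta_{xx}+b\eta_x+V\eta=0,\qquad
b:=au+\frac{f_x}f=\frac{u_x}u-(2-a)u.
$$
Hence $w=\eta_x$ satisfies
$$
w_t+\tfrac12w_{xx}+bw_x+(b_x+V)w=-V_x\eta\leq0.
$$
We check the other hypotheses of Lemma \ref{mp}. By \eqref{sh1}, $b\leq1/x$ and
$b_x\leq0$, while $V\leq2$. Both $y$ and $u$ are smooth and odd in $x$, and $u_x>0$.
So $\eta$ extends to an even function of $x$ whose $x$-derivatives are jointly
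continuous, and $w(t,0)=0$. Since $u$ is bounded away from zero for $x\geq1$, we have
$|w|\leq Ce^{2x}$. At time $q_l$, $\eta=2u_xe^{2U}$, so
$w=2(u_{xx}+2uu_x)e^{2U}\geq0$ by \eqref{sh2}.

It follows that $w\geq0$, that is, $y_x\geq(u_x/u-2u)y$. Finally, Lemma \ref{shape}
gives
$$
\frac{u_x}u-2u\geq\frac{1-\vartheta^2}\vartheta-2\vartheta
=\frac{1-3\vartheta^2}\vartheta.
$$
Taking $t=0$ proves \eqref{key2}.
\end{proof}

We also need two known monotonicity properties. The first is used at $h=0$ in
\cite{CIM}, where it is derived from the work of Panchenko \cite{P05}. The second is
contained in the proof of \cite[Theorem 1]{AC16}. One comparison gives both.

\begin{lemma}\label{comp}
For $h\geq0$ and $1\leq l\leq k$,
$$
\partial_{q_j}p_l(h)\leq0\quad(j\neq l),\qquad
\sum_{j=1}^kq_j\partial_{q_j}p_l(h)+\frac h2p_l'(h)\geq0.
$$
\end{lemma}

\begin{proof}
Consider two triples $(a^i,u^i,v^i)$, $i=1,2$, with the regularity, parity and
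monotonicity in $x$ of $(a,u,v_l)$. Put
$\LL^i=\partial_t+\frac12\partial_{xx}+a^iu^i\partial_x$. Suppose that
$\LL^iu^i=0$, $\LL^iv^i=0$, and $v^i=(u^i)^2$ at time $q_l$. We claim that if
$0\leq a^1\leq a^2$ and $u^1(T,x)\leq u^2(T,x)$ for $x\geq0$, then $v^1\leq v^2$.
Indeed, for $x\geq0$,
$$
(\LL^1+a^1\partial_xu^2)(u^2-u^1)=-(a^2-a^1)u^2\partial_xu^2\leq0,
$$
so $u^1\leq u^2$ there by Lemma \ref{mp}. By parity,
$\LL^1(v^2-v^1)=(a^1u^1-a^2u^2)\partial_xv^2\leq0$ on the whole line, and
$v^2\geq v^1$ at time $q_l$. It\^o's formula for the diffusion associated with
$\LL^1$ proves the claim.

Increasing $q_j$ for $j\neq l$ lowers $a$ and leaves $q_l$ unchanged. This gives the
first inequality. For the second, let $\beta\geq1$, take the functions $u$ and $v_l$
of the path $\beta^2q$, and evaluate them at $(\beta^2t,\beta x)$. They form a triple
as above, with coefficient $\beta a$ and terminal value $\tanh(\beta x)$. By the
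claim, the value of $p_l$ at $(\beta^2q,\beta h)$ is at least its value at $(q,h)$.
Differentiate at $\beta=1$.
\end{proof}

In \cite{CIM}, concavity at $h=0$ is deduced from the signs of the off-diagonal
entries and of the row sums of the Hessian. We use a weighted form of that argument.

\begin{lemma}\label{hess}
Let $h\geq0$ and $A_{lj}=\partial_{q_l}\partial_{q_j}\Psi(q,h)$. For all
$\zeta\in\R^k$,
\begin{align}
\sum_{l,j}A_{lj}\zeta_l\zeta_j&\leq\frac14\sum_l\delta_l\,hp_l'(h)\frac{\zeta_l^2}{q_l},
\label{h1}\\
\sum_{l,j}A_{lj}\zeta_l\zeta_j&\leq-\frac14\sum_l\delta_l\,p_l''(h)\zeta_l^2.\label{h2}
\end{align}
\end{lemma}

\begin{proof}
The symmetric matrix $A_{lj}=-\frac12\delta_l\partial_{q_j}p_l(h)$ is nonnegative off
the diagonal, by Lemma \ref{comp}. For any vector $\omega$ with positive entries,
$2\zeta_l\zeta_j\leq\zeta_l^2\omega_j/\omega_l+\zeta_j^2\omega_l/\omega_j$. Hence
$$
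\sum_{l,j}A_{lj}\zeta_l\zeta_j\leq\sum_l\frac{(A\omega)_l}{\omega_l}\zeta_l^2.
$$
For $\omega_l=q_l$, Lemma \ref{comp} gives \eqref{h1}. For $\omega_l=1$, the first
equality in \eqref{shift} gives $\sum_j\partial_{q_j}p_l=\frac12p_l''$, and
\eqref{h2} follows.
\end{proof}

\section{Proofs of the main results}\label{sec5}

\begin{proof}[\bf Proof of Theorem \ref{thm3}]
By symmetry, assume $h\geq0$. Any two paths are bounded almost everywhere limits of
paths of the form \eqref{step} with common $(m_l)$. By \eqref{lip}, it is enough to
prove the concavity statements for such paths, with $\kappa$ as described.

$(i)$ Let $Q_l=\gamma_\tau q_l^{1-\theta_\tau}\tilde q_l^{\,\theta_\tau}$ and
$x=\sqrt{\gamma_\tau}h$. Then $0<Q_1<\cdots<Q_k<T$, where $T$ depends only on
$\gamma_0,\gamma_1$ and the bound on the paths. Let dots denote derivatives in
$\tau$, and put
$$
g=\frac{\gamma_1-\gamma_0}{\gamma_\tau},\qquad
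d_l=\dot\theta_\tau\log\frac{\tilde q_l}{q_l}
=\frac{\gamma_0\gamma_1}{\gamma_\tau^2}\log\frac{\tilde q_l}{q_l}.
$$
Since $\dot g=-g^2$ and $\dot d_l=-2gd_l$,
$$
\dot Q_l=Q_l(g+d_l),\qquad\ddot Q_l=Q_ld_l^2,\qquad
\dot x=\frac{gx}2,\qquad\ddot x=-\frac{g^2x}4.
$$
Below, $A$, $p_l$ and $u=u(0,\cdot)$ are evaluated at the path $Q$ and the field $x$.
By \eqref{grad} and \eqref{h1},
\begin{align*}
\ddot\varphi&=\sum_{l,j}A_{lj}\dot Q_l\dot Q_j-\sum_l\delta_lp_l'\dot Q_l\dot x
-\frac12\sum_l\delta_lp_l\ddot Q_l+u_x\dot x^2+u\ddot x\\
&\leq\frac14\sum_l\delta_lQ_l\Bigl(xp_l'(g+d_l)^2-2xp_l'\,g(g+d_l)-2p_ld_l^2\Bigr)
-\frac{g^2x}4(u-xu_x)\\
&=-\frac14\sum_l\delta_lQ_l\Bigl(xp_l'\,g^2+(2p_l-xp_l')d_l^2\Bigr)
-\frac{g^2x}4(u-xu_x).
\end{align*}
Every term of the last sum is nonnegative by \eqref{key1}. So \eqref{sh1} yields
$$
\ddot\varphi\leq-\frac{g^2x}4e^{-6T}\Bigl(\tanh x-\frac x{\cosh^2x}\Bigr)\leq0.
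$$
If $h>0$ and $\gamma_0\neq\gamma_1$, the middle expression is continuous and negative
for $\tau\in[0,1]$. We take $-2\kappa$ to be its maximum.

$(ii)$ By Lemma \ref{key}, $p_l''\geq0$ on $(0,h_*]$, and also at $0$ by continuity.
For $h\leq h_*$, \eqref{h2} then shows that $\Psi(\cdot,h)$ is concave on the convex
set $\{0<q_1<\cdots<q_k\}$. For $h>h_*$, concavity fails along constant paths by
\eqref{rs}.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm1}]
By \eqref{time}, the claims about $\Phi_{\alpha,\sqrt\gamma}$ follow from
Theorem \ref{thm3}$(i)$ with $q=\tilde q=\xi'\circ\alpha^{-1}$ and from
Theorem \ref{thm3}$(ii)$. The function $\hp(\gamma)$ is a minimum of strictly concave
functions that is attained for each $\gamma$, so it is strictly concave.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm2}]
The duality argument follows \cite{AC16}. Let $\pi=\alpha^{-1}$ and
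$q=\gamma\xi'(\pi)$. By \eqref{time} and integration by parts,
$$
\hp(\alpha,\gamma)=\log2+\Psi(q,\sqrt\gamma h)+\frac\gamma2\int\pi\xi'(\pi)
+\frac\gamma2\int_0^1\alpha\xi'.
$$
By \eqref{var}, this is differentiable in $\gamma$, and
$$
\partial_\gamma\hp(\alpha,\gamma)=\frac12\int(\pi-p_{q,\sqrt\gamma h})\xi'(\pi)
+\frac12\int_0^1\alpha\xi'+\frac h{2\sqrt\gamma}\mu_{q,\sqrt\gamma h}.
$$
The Parisi measure satisfies the self-consistency equation
$p_{q,\sqrt\gamma h}=\pi$ \cite[Proposition 1]{C17}. Hence
\begin{equation}\label{slope}
(\partial_\gamma\hp)(\alpha_\gamma,\gamma)=\mathcal E(\alpha_\gamma,\chi_\gamma).
\end{equation}
By \eqref{sh1}, $e^{-6T}(\vartheta-x(1-\vartheta^2))\leq u\leq\vartheta$ for $x>0$.
These bounds pass to all paths, so $0<\chi_\gamma<1$.

For every $(\alpha,\chi)$,
\begin{equation}\label{young}
\hg(\alpha,\chi)+\gamma\mathcal E(\alpha,\chi)\geq\hp(\alpha,\gamma)\geq\hp(\gamma).
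\end{equation}
The second inequality is an equality exactly when $\alpha=\alpha_\gamma$. By
Theorem \ref{thm1}, the first is an equality exactly when
$\partial_\gamma\hp(\alpha,\gamma)=\mathcal E(\alpha,\chi)$. In view of \eqref{slope}
and $h\neq0$, both are equalities exactly at $(\alpha_\gamma,\chi_\gamma)$. This
proves \eqref{leg1} and the uniqueness of its minimizer.

Applying \eqref{young} to $(\alpha_\gamma,\chi_\gamma)$ at each $\gamma'>0$ gives
\eqref{leg2}, and the maximizer is unique because $\hp$ is strictly concave. Finally,
$\hg(\cdot,0)+\gamma\mathcal E(\cdot,0)$ is lower semicontinuous on the compact space
$\mathcal M$, so it attains its infimum. That value exceeds $\hp(\gamma)$ because
$\chi_\gamma\neq0$.
\end{proof}

We turn to multi-species models, and first state the two results that we quote. Let
$I$ be the convex conjugate of $\log\cosh$, and fix $T>0$ with
$T\geq\max_s\partial_s\xi(\one)/\lambda_s$. For a $[-1,1]$-valued martingale $M$ on
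$[0,T]$ in the filtration of a Brownian motion $W$, and for $x\in\R$, put
$$
\mathcal A(M,x)=xM(0)+\e\bigl[M(T)W_T-I(M(T))\bigr]
-\frac12\int_0^T\bigl(1-\e M(t)^2\bigr)dt.
$$

\medskip\noindent{\bf (A)} \cite[Theorem 1.1]{BM}. {\it With the maximum taken over
families $(M_s)_{s\in S}$ of such martingales, and attained,
\begin{align*}
F(\xi,h)=\log2+\frac{\xi(\one)}2+\max_{(M_s)}\Bigl\{&\sum_s\lambda_s\mathcal A(M_s,h_s)\\
&-\frac12\sup_{y\in[0,1]^S}\Bigl(\xi(y)
-\sum_s\lambda_s\int_0^T\bigl(y_s-\e M_s(t)^2\bigr)_+dt\Bigr)\Bigr\}.
\end{align*}}

\noindent{\bf (B)} \cite{CM,Ch,BM}. {\it There is a critical point $(p,q)\in\D$ with
$F(\xi,h)=\J_{\xi,h}(p,q)$.}

\medskip
Statement (B) is the critical point representation of Chen and Mourrat \cite{CM}, in
the multi-species form of \cite{Ch}, with the field absorbed into the reference
measure. Its hypothesis is the pointwise convergence of the enriched free energy,
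which is proved in \cite{BM}. To compare notation, take $t=1/2$ in those papers.
Their covariance function is $x\mapsto\xi((x_s/\lambda_s)_s)$, their paths are
$(\lambda_sp_s)_s$ and $q/2$, their Brownian time is half of ours, and their initial
condition is $\psi_\circ(q_s/2;h_s)=-\Psi(q_s,h_s)$.

Theorem \ref{thm4} rests on two lemmas. The first bounds $F$ by a value of $\J$ on
each level set of $pq$. The second shows that a critical point maximizes $\J$ on its
level set, and controls this maximum as the temperature varies.

\begin{lemma}\label{upper}
For every $\rho\in\Q^S$, there is $(p,q)\in\D$ with $pq=\rho$ and
$F(\xi,h)\leq\J_{\xi,h}(p,q)$. For every $p\in\Q^S$ with $p\leq\one$, there is
$q\in\Q^S$ with $F(\xi,h)\leq\J_{\xi,h}(p,q)$.
\end{lemma}

\begin{proof}
Let $(M_s)$ be a maximizer in (A). Define $e_s(t)=\e M_s(t)^2$ for $t\leq T$ and
$e_s(t)=1$ for $t>T$. This function is nondecreasing. We first recall the easy half
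of the martingale representation of $\Psi$ \cite{AC15b,M25}: for every $q_s\in\Q$,
\begin{equation}\label{easy}
\Psi(q_s,h_s)\geq\mathcal A(M_s,h_s)-\frac12\int_0^1\int_0^{q_s(r)}e_s(t)dt\,dr.
\end{equation}
To prove it, drop the index $s$ and suppose that $q$ has the form \eqref{step}. Let
$Y_t=h+\int_0^taM+W_t$. The drift of $U(t,Y_t)$ is $a(uM-u^2/2)\leq aM^2/2$.
Combining this with $\log\cosh Y_T\geq M(T)Y_T-I(M(T))$ and $\e M(T)M(t)=e(t)$, we get
$$
\Psi(q,h)+\frac T2\geq hM(0)+\e\bigl[M(T)W_T-I(M(T))\bigr]+\frac12\int_0^Tae.
$$
This is \eqref{easy}, because $\int_0^T(1-a)e=\int_0^1\int_0^{q(r)}e(t)dt\,dr$. By
\eqref{lip}, the inequality extends to all $q\leq T$, and then to all $q$, since
$\Psi(q,h)\geq\Psi(q\wedge T,h)-\frac12\int(q-T)_+$.

Now suppose that $(p,q)\in\D$ satisfies, for all $s$ and $r$,
\begin{equation}\label{graph}
e_s(t)\leq p_s(r)\ \text{ for }t<q_s(r),\qquad e_s(t)\geq p_s(r)\ \text{ for }t>q_s(r).
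\end{equation}
Then $\int_0^T(p_s(r)-e_s)_+=p_s(r)q_s(r)-\int_0^{q_s(r)}e_s$. Take $y=p(r)$ in (A),
integrate over $r$, and use \eqref{easy}. The result is
$F(\xi,h)\leq\J_{\xi,h}(p,q)$.

It remains to arrange \eqref{graph}. Given $p$, take
$q_s(r)=\inf\{t\geq0:e_s(t)\geq p_s(r)\}$. Given $\rho$, take
$$
q_s(r)=\inf\{t\geq0:te_s(t)\geq\rho_s(r)\},\qquad p_s=\rho_s/q_s,
$$
with $0/0=0$. Then $q_s$ is nondecreasing and
$\rho_s\leq q_s\leq\max(T,\rho_s)$, so $p_s\leq1$. Where $\rho_s=0$ we have
$p_s=q_s=0$, and elsewhere $e_s(q_s-)\leq p_s\leq e_s(q_s+)$. This gives
\eqref{graph}. To see that $p_s$ is nondecreasing, let $r<r'$. If $q_s(r)=q_s(r')$,
use $\rho_s(r)\leq\rho_s(r')$. Otherwise, apply \eqref{graph} at a time strictly
between $q_s(r)$ and $q_s(r')$.
\end{proof}

\begin{lemma}\label{tangent}
Let $(p,q)$ be a critical point of $\J_{\xi,h}$, and let
$(\tilde p,\tilde q)\in\D$ satisfy $\tilde p\tilde q=pq$. For every $\gamma>0$,
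$$
\J_{\gamma\xi,\sqrt\gamma h}(\tilde p,\gamma\tilde q)\leq\J_{\xi,h}(p,q)+(\gamma-1)E,
\qquad E:=\frac12\Bigl(\xi(\one)-\int\xi(p)+\sum_s\lambda_sh_s\mu_{q_s,h_s}\Bigr).
$$
The inequality is strict if $h\neq0$ and $\gamma\neq1$.
\end{lemma}

\begin{proof}
Let $\rho=pq$. Define $\ell_s=\log(q_s/\tilde q_s)=\log(\tilde p_s/p_s)$ where
$\rho_s>0$, and $\ell_s=0$ elsewhere. Since $\rho_s\leq q_s,\tilde q_s\leq C$ for
some $C$, the function $\rho_s|\ell_s|\leq\rho_s\log(C/\rho_s)$ is bounded. We claim
that
\begin{equation}\label{tan1}
\Psi(\gamma\tilde q_s,\sqrt\gamma h_s)+\kappa_s\leq\Psi(q_s,h_s)
+\frac{\gamma-1}2\Bigl(h_s\mu_{q_s,h_s}-\int\rho_s\Bigr)+\frac\gamma2\int\rho_s\ell_s,
\end{equation}
where $\kappa_s\geq0$, and $\kappa_s>0$ if $h_s\neq0$ and $\gamma\neq1$.

Drop the index $s$. Apply Theorem \ref{thm3}$(i)$ to $q+\varepsilon$ and
$\tilde q+\varepsilon$, with $\gamma_0=1$, $\gamma_1=\gamma$ and $0<\varepsilon<1/2$.
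It gives $\varphi(1)+\kappa\leq\varphi(0)+\dot\varphi(0)$, with $\kappa$ independent
of $\varepsilon$. By \eqref{var},
$$
\dot\varphi(0)=\frac{\gamma-1}2h\mu_{q+\varepsilon,h}
-\frac12\int p_{q+\varepsilon,h}\,(q+\varepsilon)
\Bigl(\gamma-1-\gamma\log\frac{q+\varepsilon}{\tilde q+\varepsilon}\Bigr).
$$
By \eqref{crit} and \eqref{shift},
$p_{q+\varepsilon,h}\,(q+\varepsilon)=\rho+O(\sqrt\varepsilon)$. The logarithm is
$O(\log(1/\varepsilon))$, so the error term does not contribute in the limit. On
$\{\rho>0\}$, the logarithm tends to $\ell$ and its absolute value is at most
$|\ell|$. Dominated convergence proves \eqref{tan1}.

Next, fix $r$. By \eqref{crit},
$\lambda_s\rho_s=p_s\partial_s\xi(p)=\sum_nn_sc_np^n$. If $c_np^n>0$, it follows that
$\rho_s>0$ whenever $n_s>0$, and so
\begin{equation}\label{mono}
c_n\tilde p^{\,n}=c_np^n\exp\Bigl(\sum_sn_s\ell_s\Bigr)
\geq c_np^n\Bigl(1+\sum_sn_s\ell_s\Bigr).
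\end{equation}
If $c_np^n=0$, the inequality between the outer terms is trivial. Summing over $n$,
\begin{equation}\label{tan2}
\xi(\tilde p)\geq\xi(p)+\sum_s\lambda_s\rho_s\ell_s.
\end{equation}
Insert \eqref{tan1} and \eqref{tan2} into
$$
\J_{\gamma\xi,\sqrt\gamma h}(\tilde p,\gamma\tilde q)=\log2
+\sum_s\lambda_s\Bigl(\Psi(\gamma\tilde q_s,\sqrt\gamma h_s)+\frac\gamma2\int\rho_s\Bigr)
+\frac\gamma2\Bigl(\xi(\one)-\int\xi(\tilde p)\Bigr).
$$
The terms containing $\ell_s$ cancel, and we are left with the upper bound
$\J_{\xi,h}(p,q)+(\gamma-1)E-\sum_s\lambda_s\kappa_s$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm4}]
$(i)$ Take the critical point $(p,q)$ from (B), and let $\gamma>0$. Apply
Lemma \ref{upper} to the model $(\gamma\xi,\sqrt\gamma h)$ with $\rho=\gamma pq$, and
write the resulting pair as $(\tilde p,\gamma\tilde q)$. By Lemma \ref{tangent},
$$
F(\gamma\xi,\sqrt\gamma h)\leq\J_{\gamma\xi,\sqrt\gamma h}(\tilde p,\gamma\tilde q)
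\leq F(\xi,h)+(\gamma-1)E,
$$
and the last inequality is strict if $h\neq0$ and $\gamma\neq1$. The same argument
applies to $(\gamma_0\xi,\sqrt{\gamma_0}h)$ for each $\gamma_0>0$. Thus the graph of
$\gamma\mapsto F(\gamma\xi,\sqrt\gamma h)$ lies below a line through each of its
points. When $h\neq0$, it meets that line only once. This proves $(i)$.

$(ii)$ By Lemma \ref{upper}, the supremum in \eqref{minmax} is at least $F(\xi,h)$
for every $\rho$. If $(p,q)$ is a critical point and $\rho=pq$, this supremum equals
$\J_{\xi,h}(p,q)$, by Lemma \ref{tangent} with $\gamma=1$. So every critical value is
at least $F(\xi,h)$. Both claims now follow from (B).

$(iii)$ Suppose that $\max_s|h_s|\leq h_*$. By Lemma \ref{upper}, the supremum in
\eqref{hopf} is at least $F(\xi,h)$ for every $p$. Let $(p,q)$ be as in (B). The
function $\J_{\xi,h}(p,\cdot)$ is concave by Theorem \ref{thm3}$(ii)$, and its
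derivative vanishes at $q$ by \eqref{crit} and \eqref{var}. Its supremum is therefore
$\J_{\xi,h}(p,q)=F(\xi,h)$, which proves \eqref{hopf}.

If \eqref{hopf} holds for every $\xi$, then $F(\cdot,h)$ is a minimum of affine
functions, so it is concave. Finally, suppose that $F(\cdot,h)$ is concave. For
$\xi(x)=t\lambda_sx_s$, the Hamiltonian consists of independent fields of variance
$t$ on the species $s$. Hence $F(\xi,h)$ equals $\lambda_s(\Psi(t,h_s)+t/2)$ plus a
constant, and \eqref{rs} forces $|h_s|\leq h_*$.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{prop1}]
The function $G$ is the limit of the finite-volume free energies $G_N$, which are
convex in $\beta$. So its left derivative is at most its right derivative.
Theorem \ref{thm4}$(i)$ gives the opposite inequality. Thus $G$ is differentiable,
$G'$ is nondecreasing, and $G'/\beta$ is nonincreasing, strictly if $h\neq0$. For
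$\beta<\beta'$, this gives
$$
0\leq G'(\beta')-G'(\beta)\leq(\beta'-\beta)G'(\beta)/\beta,
$$
which is the first assertion. By convexity, $G_N'\to G'$. Gaussian integration by
parts gives
$$
\frac{G_N'(\beta)}\beta=\xi(\one)
-\e\Bigl\langle\xi(R_{1,2})-\frac{h\cdot\sigma^1}{\beta N}\Bigr\rangle_\beta+o(1),
$$
and the remaining assertions follow.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{prop2}]
For $b\in\R$, let $\xi_b$ be obtained from $\xi$ by multiplying the coefficient $c_n$
by $e^b$. Lemma \ref{upper} provides $(\tilde p,\tilde q)\in\D$ with
$\tilde p\tilde q=pq$ and $F(\xi_b,h)\leq\J_{\xi_b,h}(\tilde p,\tilde q)$. For this
monomial, add $b$ to the exponent in \eqref{mono}. Then \eqref{tan2} becomes
$\xi_b(\tilde p)\geq\xi(p)+bc_np^n+\sum_s\lambda_s\rho_s\ell_s$. Using \eqref{tan1}
with $\gamma=1$ and Theorem \ref{thm4}$(ii)$, we get
$$
F(\xi_b,h)\leq F(\xi,h)+\frac{c_n}2\Bigl(e^b-1-b\int p^n\Bigr),
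$$
with equality at $b=0$. The left side is a convex function of $e^{b/2}$, and the
right side is smooth. So the left side is differentiable at $b=0$, with derivative
$\frac{c_n}2(1-\int p^n)$. The finite-volume free energies are also convex in
$e^{b/2}$, so their derivatives at $b=0$ converge to this number. By Gaussian
integration by parts, these derivatives equal
$\frac{c_n}2(1-\e\langle R_{1,2}^n\rangle_1)+o(1)$.
\end{proof}

\end{document}
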